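\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SL}{SL}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.1em}

\title[An Andreev theorem in pseudo-hyperbolic space]{An Andreev theorem in
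pseudo-hyperbolic space and four-dimensional representations of reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which Coxeter groups with nerve a $2$-sphere act by reflections,
properly and cocompactly, on a spacelike $3$-manifold in a pseudo-hyperbolic
space $\HH^{3,q}$. They are exactly the groups with no irreducible affine
standard subgroup of rank at least three. One can always take $q=2$, and no
smaller value works for all of them. Andreev's condition on circuits of length
four disappears, so graph manifolds and mixed manifolds occur. As an
application, every Coxeter group with planar nerve and no such affine subgroup
is virtually a discrete subgroup of $\SL_4(\RR)$.
\end{abstract}
\maketitle

\section{Introduction}

A Coxeter group $W$ whose nerve is a $2$-sphere is the fundamental group of a
closed $3$-dimensional reflection orbifold. Andreev's
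theorem~\cite{Andreev,RHD} decides when this orbifold is hyperbolic. Its
principal conditions exclude two kinds of incompressible Euclidean
$2$-orbifolds: triangles, which come from irreducible affine subgroups of rank
three, and rectangles, which come from circuits of four right angles. Some
Euclidean triangles become admissible in convex projective geometry. That
geometry still excludes graph manifolds: by a theorem of
Benoist~\cite{Benoist}, all geometric pieces of an irreducible convex
projective $3$-manifold are hyperbolic.

Another extension of hyperbolic geometry uses spacelike submanifolds of
\[
\HH^{p,q}=\{x\in\RR^{p,q+1}:\ip xx=-1\}.
\]
Beyrer and Kassel~\cite{BK} showed that groups acting cocompactly on such
submanifolds of dimension $p$ give rise to connected components of discrete
and faithful representations. Examples that are not hyperbolic lattices were
constructed by Lee and Marquis~\cite{LM} from particular Coxeter groups, and by
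Monclair, Schlenker, and Tholozan~\cite{MST} from Gromov--Thurston manifolds.
Lai and Wan~\cite{LW} recently found a reflection form of positive index four
for one flag $3$-sphere. For arbitrary Coxeter groups, the constructions of
Vinberg~\cite{Vinberg} and of Danciger, Gu\'eritaud, and Kassel~\cite{DGK} use
one dimension for each generator, and the positive index is in general larger
than the dimension of the orbifold. This leads to the following realization
problem.

\begin{question}\label{question}
Which Coxeter groups with nerve a $2$-sphere act by reflections, properly and
cocompactly, on a spacelike $3$-manifold in some $\HH^{3,q}$? How large must
$q$ be?
\end{question}

We call such an action a \emph{spacelike reflection representation}; see
Definition~\ref{def:rep}. Our first theorem gives the classification and the
optimal uniform value of $q$.

\begin{theorem}\label{thm:main}
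Let $(W,S)$ be a Coxeter system whose nerve triangulates $S^2$. The following
are equivalent.
\begin{enumerate}
\item $W$ has a spacelike reflection representation in $\HH^{3,q}$ for some $q$.
\item $W$ has a spacelike reflection representation in $\HH^{3,2}$.
\item $W$ has no irreducible affine standard subgroup of rank at least three.
\end{enumerate}
The value $2$ in \textup{(ii)} cannot be lowered for $W=D_\infty^3$.
\end{theorem}

Thus the labels of $W$ are arbitrary, rectangles are no obstruction, and the
target group $\OO(3,3)$ depends neither on the number of generators nor on the
number of geometric pieces. The existence part rests on a statement about
arbitrary non-obtuse angles. We use exterior angles, and we call a cycle in a
triangulation \emph{facial} if it bounds a triangle.

\begin{theorem}\label{thm:angles}
Let $K$ be a triangulation of $S^2$ with vertex set $S$, where $|S|\ge5$. Let
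$\theta^0$ be a function from the edges of $K$ to $[\pi/2,\pi)$ such that
\begin{equation}\label{eq:hyp}
\begin{aligned}
&\theta^0(c)<2\pi&&\text{for every facial cycle }c,\\
&\theta^0(c)>2\pi&&\text{for every nonfacial $3$-cycle }c,
\end{aligned}
\end{equation}
where $\theta^0(c)$ is the sum of $\theta^0$ over the edges of $c$. Then there
are vectors $e_s\in\RR^{3,3}$, $s\in S$, with $\ip{e_s}{e_s}=1$ and
\begin{equation}\label{eq:gram}
\ip{e_s}{e_t}=\cos\theta^0_{st}\ \text{ if $st$ is an edge},\qquad
\ip{e_s}{e_t}\le-1\ \text{ if $s\ne t$ are nonadjacent}.
\end{equation}
Moreover, the inequalities $\ip x{e_s}\le0$ cut out a compact polyhedron dual
to $K$ in a totally geodesic subspace $\HH^3\subset\HH^{3,2}$.
\end{theorem}

We obtain $e_s$ by tilting the normal of a hyperbolic polyhedron in a timelike
direction $n_s\in\RR^2$. This changes the angle between two perpendicular faces
by an amount proportional to $n_s\cdot n_t$; the principle that timelike
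folding changes cone angles also underlies~\cite{MST}. An ordering of the
vertices of a planar triangulation, due to de Fraysseix, Pach, and
Pollack~\cite{FPP}, lets us choose the $n_s$ so that the total change has the
right sign on every $4$-cycle at once. The hyperbolic polyhedron required by
this choice may have obtuse angles, so we first extend Andreev's theorem
slightly beyond the non-obtuse range. Finally, the cone spanned by the $e_s$
over $K$ is a graph over every positive $3$-plane, as in the projection lemma
of Lai and Wan~\cite[Lemma~4.3]{LW}. They deduce this property from the signs
of the Gram matrix. We argue in the opposite direction and deduce the
inequality in~\eqref{eq:gram} from it.

Thurston asked whether every finitely generated $3$-manifold group embeds in
$\operatorname{GL}_4(\RR)$~\cite[Problem~3.33]{Kirby}, and
Button~\cite{Button} found closed graph manifolds for which the answer is
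negative. Since the identity component of $\OO(3,3)$ is $\SL_4(\RR)/\{\pm I\}$,
Theorem~\ref{thm:main} gives a positive answer, up to finite index, for a large
class of reflection groups.

\begin{corollary}\label{cor:linear}
Let $(W,S)$ be a Coxeter system whose nerve is a subcomplex of a triangulation
of $S^2$. Suppose that $W$ has no irreducible affine standard subgroup of rank
at least three. Then $W$ is isomorphic to a discrete reflection subgroup of
$\OO(3,3)$, and a subgroup of finite index in $W$ is isomorphic to a discrete
subgroup of $\SL_4(\RR)$.
\end{corollary}

The classification concerns actions in which the generators are reflections.
We do not treat other representations of the excluded groups, nor the least
value of $q$ for each individual group. Section~\ref{sec:prelim} contains the
definitions and the known results that we use. In Section~\ref{sec:obtuse} we
construct hyperbolic polyhedra with slightly obtuse angles. In
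Section~\ref{sec:construction} we prove Theorem~\ref{thm:angles} and the
existence part of Theorem~\ref{thm:main}. Section~\ref{sec:obstruction} treats
the affine obstruction, and Section~\ref{sec:applications} contains the proof
of the corollary and an example.

\section{Preliminaries}\label{sec:prelim}

We first discuss spacelike graphs, then hyperbolic polyhedra, and finally
linear actions of Coxeter groups.

\subsection{Spacelike graphs}
The space $\RR^{3,k}$ carries a nondegenerate symmetric form
$\ip{\cdot}{\cdot}$ of positive index three and negative index $k$. A positive
definite $3$-plane $V_+$ determines an orthogonal splitting $V_+\oplus V_-$.
We write $x=x_++x_-$ and
\[
\ip xy=x_+\cdot y_+-x_-\cdot y_-,
\]
where the dots denote Euclidean inner products, with norms $|\cdot|$. We
identify $\HH^3$ with one sheet of $\HH^{3,0}$.

\begin{definition}
A \emph{spacelike graph} is a nonempty closed subset $X\subset\RR^{3,k}$ which
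is a topological $3$-manifold without boundary and satisfies
$\ip{x-y}{x-y}>0$ for distinct $x,y\in X$. If $X\subset\HH^{3,k-1}$, the last
condition reads $\ip xy<-1$.
\end{definition}

The next lemma explains the name. Its proof follows that
of~\cite[Lemma~4.3]{LW}.

\begin{lemma}\label{lem:graph}
If $X$ is a spacelike graph and $V_+$ is any positive definite $3$-plane, then
$x\mapsto x_+$ is a homeomorphism from $X$ onto $V_+$.
\end{lemma}
\begin{proof}
Distinct points of $X$ satisfy $|x_--y_-|<|x_+-y_+|$. Hence the projection is
injective, and it is proper because $X$ is closed. It is open by invariance of
domain. Its image is therefore open and closed in $V_+$.
\end{proof}

\subsection{Triangulations and hyperbolic polyhedra}
Let $K$ be a simplicial triangulation of $S^2$ with vertex set $S$. It has
$3|S|-6$ edges and $2|S|-4$ triangles. A \emph{cycle} is a simple closed edge
path. For a function $\theta$ on the edges, the \emph{length} $\theta(c)$ of a
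cycle $c$ is the sum of $\theta$ over its edges.

\begin{definition}
A \emph{polyhedron of type $K$} is a compact convex polyhedron $P\subset\HH^3$
with faces $F_s$, $s\in S$, such that the faces indexed by $\sigma\subseteq S$
have a common point exactly when $\sigma\in K$. If $g_s\in\RR^{3,1}$ is the
outward unit normal of $F_s$, then $P=\{x\in\HH^3:\ip x{g_s}\le0\text{ for all
}s\}$. The \emph{exterior angle} $\theta_{st}\in(0,\pi)$ along an edge is given
by $\cos\theta_{st}=\ip{g_s}{g_t}$. We say that $P$ \emph{realizes} $\theta$.
\end{definition}

All vertices of such a polyhedron are trivalent. We need Andreev's theorem only
for strictly acute dihedral angles. In that case its conditions on $4$-circuits
and on quadrilateral faces hold automatically.

\begin{theorem}[{\cite{Andreev,RHD}}]\label{thm:andreev}
Suppose that $|S|\ge5$ and that $\theta$ takes values in $(\pi/2,\pi)$ and
satisfies~\eqref{eq:hyp}. Then $\theta$ is realized by a polyhedron of type $K$.
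\end{theorem}

\begin{theorem}[{\cite{RH}}]\label{thm:rigid}
Two polyhedra of type $K$ with the same exterior angles, obtuse or not, differ
by an isometry respecting the labels of the faces.
\end{theorem}

\begin{lemma}\label{lem:triangle}
Let $a,b,c\in[\pi/2,\pi)$ with $a+b+c<2\pi$. These numbers are the side lengths
of a spherical triangle. Its area is at least $\pi/2$, with equality only if
$a=b=c=\pi/2$.
\end{lemma}
\begin{proof}
The strict triangle inequalities hold, so the triangle exists. The angle
opposite to $a$ has cosine $(\cos a-\cos b\cos c)/(\sin b\sin c)\le0$, and this
vanishes only if $a=\pi/2$. The same holds for the other angles. The area is
the angle sum minus $\pi$.
\end{proof}

\subsection{Coxeter groups}
Let $(W,S)$ be a Coxeter system with $S$ finite, with labels $m_{st}$ and word
length $\ell$. For $T\subseteq S$, the \emph{standard subgroup} $W_T$ is
generated by $T$ and has \emph{rank} $|T|$. The \emph{nerve} consists of the
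sets $T$ for which $W_T$ is finite; see~\cite{Davis}. For a vector $e$ with
$\ip ee=1$, put $r_e(x)=x-2\ip xe e$.

\begin{definition}\label{def:rep}
A \emph{spacelike reflection representation} in $\HH^{3,q}$ is an injective
homomorphism $W\to\OO(3,q+1)$ which sends each $s\in S$ to a reflection $r_e$
with $\ip ee=1$, and under which $W$ acts properly and cocompactly on a
spacelike graph $X\subset\HH^{3,q}$.
\end{definition}

The image of such a representation is discrete, because the action on the
closed set $X$ is proper. The following theorem of Tits and Vinberg does not
require the vectors $e_s$ to be independent.

\begin{theorem}[{\cite{Vinberg}}]\label{thm:vinberg}
Let $e_s\in\RR^{3,k}$, $s\in S$, satisfy $\ip{e_s}{e_t}=-\cos(\pi/m_{st})$ for
$m_{st}<\infty$, including $m_{ss}=1$, and $\ip{e_s}{e_t}\le-1$ for
$m_{st}=\infty$. Suppose that some vector has negative product with every
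$e_s$. Then $s\mapsto r_{e_s}$ defines a faithful action of $W$. Put
$\Delta=\{x:\ip x{e_s}\le0\text{ for all }s\}$ and
$S(x)=\{s:\ip x{e_s}=0\}$. For $x,y\in\Delta$ and $w\in W$:
\begin{enumerate}
\item if $\ell(sw)>\ell(w)$, then $\ip{wx}{e_s}\le0$;
\item $wx=y$ if and only if $x=y$ and $w\in W_{S(x)}$.
\end{enumerate}
\end{theorem}

\section{Hyperbolic polyhedra with slightly obtuse angles}\label{sec:obtuse}

Throughout this section $K$ and $\theta^0$ are as in Theorem~\ref{thm:angles}.
We call $(K,\theta^0)$ \emph{exceptional} if $K$ is the octahedron and
$\theta^0\equiv\pi/2$. Other extensions of Andreev's theorem to obtuse angles
are given in~\cite{RH,Diaz}. The version below keeps the combinatorial type
fixed and imposes only linear conditions. We prove it by the continuity method
of~\cite{Andreev,RHD}.

\begin{proposition}\label{prop:obtuse}
Suppose that $(K,\theta^0)$ is not exceptional. There is $\eta>0$ such that
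every element of
\[
\mathcal A=\{\theta:\|\theta-\theta^0\|_\infty<\eta,\
\theta(c)>2\pi\text{ for every nonfacial cycle }c\}
\]
is realized by a polyhedron of type $K$.
\end{proposition}

\subsection{The choice of the neighborhood}
By Lemma~\ref{lem:triangle}, the values of $\theta^0$ on each triangle of $K$
determine a spherical triangle of area at least $\pi/2$. If $|S|\ge6$, the sum
of these areas exceeds $4\pi$. Indeed, there are at least eight triangles, and
equality would force $|S|=6$ and $\theta^0\equiv\pi/2$. Then~\eqref{eq:hyp}
excludes nonfacial $3$-cycles, so $K$ would be the octahedron.

We choose $\eta$ so small that $\|\theta-\theta^0\|_\infty<\eta$ implies the
following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The values of $\theta$ lie in $(\pi/3,\pi)$. In particular, every cycle
has length greater than $\pi$.
\item On each triangle $\sigma$ of $K$, they are the side lengths of a
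spherical triangle $\Delta_\sigma(\theta)$ of area greater than $2\pi/5$. In
particular, facial cycles have length less than $2\pi$.
\item If $|S|\ge6$, the areas of the $\Delta_\sigma(\theta)$ have sum greater
than $4\pi$.
\end{enumerate}

\subsection{Compactness}
In the next two lemmas, $P_j$ is a sequence of polyhedra of type $K$ whose
exterior angles $\theta_j$ converge to some $\theta\in\mathcal A$. We use the
Klein model, in which they are Euclidean convex polytopes, and we pass to
subsequences freely.

\begin{lemma}\label{lem:diameter}
The diameters of the $P_j$ are bounded.
\end{lemma}
\begin{proof}
Otherwise the length of some edge tends to infinity. Project all vertices
orthogonally to the line containing this edge. Since their number is fixed,
the edge contains a point whose distance from all the projections tends to
infinity. We move this point to the origin and the line to a fixed diameter
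$\Lambda$. Then every vertex tends to one of the two ideal endpoints of
$\Lambda$.

Let $H$ be the plane through the origin perpendicular to $\Lambda$. Every edge
of $P_j$ crossing $H$ converges to $\Lambda$. Thus $P_j\cap H$ is a convex
polygon shrinking to a point, and its exterior angles differ by $o(1)$ from
those of the crossing edges. The faces meeting $H$ form a cycle $c$ of $K$,
which we may take independent of $j$. The Gauss--Bonnet formula gives
$\theta(c)=2\pi$. This is impossible for a facial cycle by (b), and for a
nonfacial cycle because $\theta\in\mathcal A$.
\end{proof}

\begin{lemma}\label{lem:edges}
The edge lengths of the $P_j$ are bounded away from zero.
\end{lemma}
\begin{proof}
Suppose that the length $\delta_j$ of a shortest edge tends to zero. Put one of
its endpoints at the origin and dilate by $\delta_j^{-1}$. The rescaled
hyperbolic metrics converge to the Euclidean metric, and the rescaled polyhedra
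converge on compact sets to a closed convex set $Q\subset\RR^3$. We may assume
that each vertex either converges or tends to infinity. Let $D$ be the set of
triangles of $K$ dual to the convergent vertices. It has at least two elements.

At a convergent vertex, the three edges have rescaled length at least one, and
by (b) the trihedral angle does not degenerate. The polyhedron lies in this
trihedral cone and contains the tetrahedron spanned by the initial unit
segments of the edges. It therefore coincides with the cone in a ball of fixed
radius. Hence the triangles $\sigma\in D$ give distinct trivalent vertices of
$Q$. The unit outward normals at the vertex given by $\sigma$ form a copy of
$\Delta_\sigma(\theta)$ in the unit sphere, and these copies have disjoint
interiors.

Suppose first that $D$ contains all triangles. Then $Q$ is the convex hull of
these vertices, and the copies tile the sphere. By (c), $|S|=5$. Thus $K$ is
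the suspension of a $3$-cycle, and this cycle is nonfacial. In the sphere it is
a closed path of three minimizing arcs, so its length is at most $2\pi$. This
contradicts $\theta\in\mathcal A$.

In the remaining case, the set $\partial D$ of edges belonging to exactly one
triangle of $D$ is nonempty. Each of them gives an edge of $Q$ which is a ray.
Let $N$ be the set of unit vectors having nonpositive product with the
directions of all rays in $Q$. It is a convex subset of a closed hemisphere, so
its area and perimeter are at most $2\pi$. It contains the copies of
$\Delta_\sigma(\theta)$, $\sigma\in D$, and the arcs corresponding to
$\partial D$ lie on its boundary and have disjoint interiors. Consequently
$\partial D$ has total length at most $2\pi$.

Now $\partial D$ is an edge-disjoint union of cycles. By (a) and the definition
of $\mathcal A$, it is a single facial cycle. Since $|D|\ge2$, the set $D$
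consists of all triangles except one, and $|D|=2|S|-5\ge5$. By (b), the area of
$N$ exceeds $2\pi$, a contradiction.
\end{proof}

\subsection{The continuity argument}
\begin{proof}[Proof of Proposition~\ref{prop:obtuse}]
The set $\mathcal A$ is open and convex in $\RR^{3|S|-6}$. Let $\mathcal A_0$
be the set of its realized elements. For small $\varepsilon>0$, the function
$\theta^0+\varepsilon$ belongs to $\mathcal A$ and is realized by
Theorem~\ref{thm:andreev}. Thus $\mathcal A_0\ne\varnothing$.

Since all vertices are trivalent, the type of a polyhedron is unchanged by
small motions of its face planes. The polyhedra of type $K$, up to isometry,
therefore form a manifold of dimension $3|S|-6$. The angle map is continuous,
and it is injective by Theorem~\ref{thm:rigid}. Invariance of domain shows that
$\mathcal A_0$ is open.

Let $P_j$ realize $\theta_j\to\theta\in\mathcal A$. By
Lemma~\ref{lem:diameter}, we may assume that all vertices converge in $\HH^3$.
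By Lemma~\ref{lem:edges} and (b), each $P_j$ coincides with a uniformly
nondegenerate trihedral cone in a ball of fixed radius about each vertex. The
limit is thus a polyhedron with the same vertices, edges, and faces, and it
realizes $\theta$. Hence $\mathcal A_0$ is closed in $\mathcal A$, and
$\mathcal A_0=\mathcal A$.
\end{proof}

\section{The construction in signature $(3,3)$}\label{sec:construction}

We write $\RR^{3,3}=\RR^{3,1}\oplus\RR^2$, with the negative of the Euclidean
form on the second summand. We first choose the components of the normals in
$\RR^2$ and then their components in $\RR^{3,1}$.

\subsection{Plane vectors on a triangulation}
\begin{lemma}\label{lem:vectors}
For every triangulation $K$ of $S^2$ there are vectors $n_s\in\RR^2$, $s\in S$,
such that
\begin{equation}\label{eq:negative}
(n_a+n_b)\cdot(n_u+n_v)<0\qquad\text{for every $4$-cycle }a-u-b-v-a.
\end{equation}
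\end{lemma}
\begin{proof}
Draw $K$ in the plane and take a canonical ordering $s_1,\dots,s_m$ of its
vertices~\cite{FPP}. For $k\ge3$, the first $k$ vertices span a triangulated
disk $G_k$, and all later vertices lie outside it. For $k\ge4$, the neighbors
of $s_k$ in $G_{k-1}$ form a path in the boundary of $G_{k-1}$, whose internal
vertices become interior vertices of $G_k$.

Call an earlier neighbor of $s_k$ \emph{active} for $s_k$ if it also has a
neighbor later than $s_k$. An interior vertex of $G_k$ has no such neighbor.
Hence at most two vertices are active for $s_k$.

We choose pairwise nonparallel unit vectors $\nu_{s_1},\dots,\nu_{s_m}$ in this
order, so that $\nu_{s_k}\cdot\nu_u<0$ whenever $u$ is active for $s_k$. This
is possible because two open half-planes with nonparallel boundary lines have
nonempty open intersection. Put $n_{s_k}=t^k\nu_{s_k}$, where $t>0$.

Given a $4$-cycle, name its vertices so that $u$ is the earliest and $a$
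precedes $b$. Then $u$ is active for $a$, since it is adjacent to the later
vertex $b$. If $a=s_i$ and $u=s_j$, the left side of~\eqref{eq:negative} is
$t^{i+j}(\nu_a\cdot\nu_u+O(t))$. It is negative for small $t$, and there are
only finitely many $4$-cycles.
\end{proof}

\subsection{The normal vectors}
Let $K$ and $\theta^0$ be as in Theorem~\ref{thm:angles}. If they are not
exceptional, take the $n_s$ from Lemma~\ref{lem:vectors}. In the exceptional
case, assign three unit vectors at mutual angle $2\pi/3$ to the three pairs of
opposite vertices. For small $\varepsilon>0$, put
\begin{equation}\label{eq:theta}
\lambda_s=\sqrt{1+\varepsilon|n_s|^2},\qquad
\cos\theta^\varepsilon_{st}
=\frac{\cos\theta^0_{st}+\varepsilon\,n_s\cdot n_t}{\lambda_s\lambda_t}.
\end{equation}

\begin{lemma}\label{lem:realized}
For small $\varepsilon>0$, the function $\theta^\varepsilon$ is realized by a
polyhedron $P$ of type $K$.
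\end{lemma}
\begin{proof}
In the exceptional case, $\theta^\varepsilon>\pi/2$ on every edge and
\eqref{eq:hyp} persists, so Theorem~\ref{thm:andreev} applies.

Otherwise we verify that $\theta^\varepsilon\in\mathcal A$. We have
$\theta^\varepsilon\to\theta^0$ as $\varepsilon\to0$. Every nonfacial cycle has
$\theta^0$-length greater than $2\pi$, except for $4$-cycles on which
$\theta^0\equiv\pi/2$. On an edge of such a cycle $c=a-u-b-v-a$,
formula~\eqref{eq:theta} gives
$\theta^\varepsilon_{st}=\pi/2-\varepsilon\,n_s\cdot n_t+O(\varepsilon^2)$.
Therefore
\[
\theta^\varepsilon(c)
=2\pi-\varepsilon\,(n_a+n_b)\cdot(n_u+n_v)+O(\varepsilon^2)>2\pi,
\]
and Proposition~\ref{prop:obtuse} applies.
\end{proof}

Fix such an $\varepsilon$, let $g_s$ be the outward unit normals of $P$, and
define
\begin{equation}\label{eq:normals}
e_s=(\lambda_sg_s,\sqrt\varepsilon\,n_s)\in\RR^{3,1}\oplus\RR^2.
\end{equation}
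Then $\ip{e_s}{e_s}=1$, and $\ip{e_s}{e_t}=\cos\theta^0_{st}$ on edges
by~\eqref{eq:theta}. For $x\in\HH^3\subset\RR^{3,1}$ we have
$\ip x{e_s}=\lambda_s\ip x{g_s}$, so the inequalities $\ip x{e_s}\le0$ cut out
$P$. By Lemma~\ref{lem:triangle}, for each $\sigma\in K$ the vectors $e_s$,
$s\in\sigma$, have a positive definite Gram matrix.

\subsection{Nonadjacent faces}
For $\sigma\in K$, let $C_\sigma$ be the set of nonnegative combinations of the
$e_s$, $s\in\sigma$. Put $C=\bigcup_{\sigma\in K}C_\sigma$.

\begin{lemma}\label{lem:cone}
The set $C$ is a spacelike graph, and $C_\sigma\cap C_\tau=C_{\sigma\cap\tau}$.
\end{lemma}
\begin{proof}
Consider the polar cone
$P^\circ=\{y\in\RR^{3,1}:\ip xy\le0\text{ for all }x\in P\}$. Its proper faces
are the simplicial cones spanned by the $g_s$, $s\in\sigma$, for $\sigma\in K$.
Fix $o\in\HH^3$. Since $\ip xo<0$ on $P$, the vector $o$ lies in the interior
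of $P^\circ$ and $-o\notin P^\circ$. Every line parallel to $o$ therefore meets
$\partial P^\circ$ exactly once. Thus the proper faces project to a complete
simplicial fan in $V_+=o^\perp\subset\RR^{3,1}$.

The projection of $e_s$ to $V_+$ is a positive multiple of that of $g_s$. It
follows that $C_\sigma\cap C_\tau=C_{\sigma\cap\tau}$, and that $C$ is the
graph of a continuous map $f:V_+\to V_-$ which is linear on each cone of the
fan. Each linear piece has operator norm less than one, because its graph is
positive definite. Hence $|f(x)-f(y)|<|x-y|$ for $x\ne y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:angles}]
It remains to show that $\ip{e_s}{e_t}\le-1$ for distinct nonadjacent $s,t$.
By Lemma~\ref{lem:cone}, we may write $\ip{e_s-e_t}{e_s-e_t}=L^2$ with $L>0$.
Choose a positive definite $3$-plane containing $e_s-e_t$. By
Lemma~\ref{lem:graph}, the segment between the projections of $e_t$ and $e_s$
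to this plane lifts to a piecewise affine path $\gamma:[0,1]\to C$ from $e_t$
to $e_s$. The projection of $\gamma'$ is $e_s-e_t$, and the orthogonal
complement of the plane is negative definite. Hence
\begin{equation}\label{eq:speed}
\ip{\gamma'}{\gamma'}\le L^2.
\end{equation}

Define $\phi_s:C\to\RR$ by $\phi_s(y)=\max\{\ip{e_s}y,0\}$ on the cones
$C_\sigma$ with $s\in\sigma$, and by zero on the other cones. The definitions
agree on intersections, because $\ip{e_s}{e_u}\le0$ for every neighbor $u$ of
$s$. Define $\phi_t$ in the same way. No simplex contains both $s$ and $t$. On
each $C_\sigma$, the function $\psi=\phi_s-\phi_t$ is therefore $1$-Lipschitz
for the Euclidean metric induced by the form. Since $\psi(e_s)=1$ and
$\psi(e_t)=-1$, inequality~\eqref{eq:speed} gives $L\ge2$. Thus
$2-2\ip{e_s}{e_t}\ge4$.
\end{proof}

\subsection{The action of the Coxeter group}
\begin{proposition}\label{prop:existence}
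In Theorem~\ref{thm:main}, condition \textup{(iii)} implies condition
\textup{(ii)}.
\end{proposition}
\begin{proof}
Let $K$ be the nerve. If $|S|=4$, then $W$ is infinite and all its proper
standard subgroups are finite. By Lann\'er's classification
\cite[Section~6.9]{Davis}, it is irreducible affine or is generated by the
reflections in a compact simplex of $\HH^3$. The first case is excluded, and in
the second we take $X=\HH^3\subset\HH^{3,2}$.

Suppose that $|S|\ge5$, and put $\theta^0_{st}=\pi-\pi/m_{st}$ on edges. A
$3$-cycle has length less than, equal to, or greater than $2\pi$ according as
its vertices generate a finite, an irreducible affine, or a hyperbolic triangle
group. Thus (iii) gives~\eqref{eq:hyp}. Take $e_s$ and $P$ from
Theorem~\ref{thm:angles}. Theorem~\ref{thm:vinberg} yields a faithful action of
$W$ by reflections, with $P\subset\Delta$. For $x\in P$, the set $S(x)$ indexes
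the faces containing $x$, so it is a simplex of $K$.

Let $\mathcal U$ be the quotient of $W\times P$ in which $(w,x)$ is identified
with $(w',x)$ when $w^{-1}w'\in W_{S(x)}$. Near $x$, the polyhedron with its
faces is homeomorphic to a chamber of the finite group $W_{S(x)}$ in $\RR^3$.
Hence $\mathcal U$ is a $3$-manifold, and $W$ acts on it properly and
cocompactly~\cite[Chapters~5 and~10]{Davis}. The map
\[
\Phi:\mathcal U\longrightarrow\HH^{3,2},\qquad \Phi[w,x]=wx,
\]
is continuous and equivariant, and it is injective by
Theorem~\ref{thm:vinberg}(ii). We show that its image $X$ has spacelike secants
and that $\Phi$ is proper. These two facts complete the proof.

If $y\in P$ and $\ell(sw)>\ell(w)$, Theorem~\ref{thm:vinberg}(i) gives
\begin{equation}\label{eq:step}
swy=wy+2\,|\ip{wy}{e_s}|\,e_s.
\end{equation}
By induction, $wy-y$ is a nonnegative combination of the $e_s$. For
$x,y\in P$ we obtain
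\[
\ip x{wy}\le\ip xy\le-1.
\]
Suppose that $\ip x{wy}=-1$. Then $x=y$, and the nonnegative combination
$z=wx-x$ is orthogonal to $x$. It therefore involves only the $e_s$ with
$s\in S(x)$, which span a positive definite subspace. Since
$\ip zz=-2-2\ip x{wx}=0$, we get $z=0$. By equivariance, any two distinct
points of $X$ have product less than $-1$.

For properness, fix $x_0$ in the interior of $P$ and put
$a=\min_s|\ip{x_0}{e_s}|>0$. If $g\ne1$, we apply~\eqref{eq:step} along a
reduced word for $g$. The first step alone gives
$\ip{x_0}{gx_0}\le-1-2a^2$. For $g=w^{-1}sw$, the left side equals
$-1-2\ip{wx_0}{e_s}^2$. Thus $|\ip{wx_0}{e_s}|\ge a$ for all $w$ and $s$,
and~\eqref{eq:step} gives
\begin{equation}\label{eq:growth}
wx_0=x_0+\sum_sc_s(w)e_s,\qquad c_s(w)\ge0,\qquad
\sum_sc_s(w)\ge2a\,\ell(w).
\end{equation}
Suppose that $w_ky_k$ is bounded, where $y_k\to y\in P$ and
$\ell(w_k)\to\infty$. Divide $w_k^{-1}x_0$ by $\sum_sc_s(w_k^{-1})$ and pass to
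a subsequence. The limit is $z=\sum_sc_se_s$, with $c_s\ge0$ and
$\sum_sc_s=1$. It satisfies $\ip zz=0$. It also satisfies $\ip zy=0$, because
$\ip{w_k^{-1}x_0}{y_k}=\ip{x_0}{w_ky_k}$ is bounded. Hence the coefficients
$c_s$ are supported on $S(y)$, where the Gram matrix is positive definite. This
contradiction proves that $\Phi$ is proper.
\end{proof}

\section{The affine obstruction}\label{sec:obstruction}

In this section we fix a spacelike reflection representation of $W$ in
$\HH^{3,q}$, with invariant spacelike graph $X$. We identify $W$ with its
image. Every conjugate of a generator has the form $r_e$ with $\ip ee=1$.

\begin{lemma}\label{lem:displacement}
If $t\in W$ has infinite order, then $\sup_{x\in X}\ip x{tx}<-1$.
\end{lemma}
\begin{proof}
Otherwise cocompactness gives points $y_k\to y\in X$ and conjugates $t_k$ of
$t$ with $\ip{y_k}{t_ky_k}\to-1$. Suppose that $t_ky_k$ has a bounded
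subsequence. Since $X$ is closed and the action is proper, $t_k$ is constant
along a further subsequence. This element of infinite order then fixes $y$,
which contradicts properness.

We may therefore assume that positive multiples of $t_ky_k$, with factors
tending to zero, converge to a nonzero vector $\xi$. It satisfies
\[
\ip\xi\xi=0,\qquad \ip y\xi=0,\qquad \ip x\xi\le0\quad(x\in X).
\]
Choose a splitting with $y\in V_-$ and normalize so that $|\xi_+|=|\xi_-|=1$.
Then $y$ and $\xi_-$ are orthonormal in $V_-$. By Lemma~\ref{lem:graph}, there
is $x\in X$ with $x_+=\xi_+$, and $|x_-|^2=2$. The inequalities $\ip xy<-1$ and
$\ip x\xi\le0$ give $x_-\cdot y>1$ and $x_-\cdot\xi_-\ge1$. Hence $|x_-|^2>2$,
a contradiction.
\end{proof}

\begin{lemma}\label{lem:lorentz}
Let $r_e,r_{e'}\in W$ be conjugates of generators, and suppose that
$t=r_er_{e'}$ has infinite order. Then $|\ip e{e'}|>1$. In particular, $e$ and
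$e'$ span a plane of inertia $(1,1)$.
\end{lemma}
\begin{proof}
Changing the sign of $e'$ if necessary, write $\ip e{e'}=-c$ with $c\ge0$. If
$c<1$, then $t$ rotates a positive definite plane and fixes its orthogonal
complement. Its orbits are bounded, which contradicts properness.

Suppose that $c=1$. Then $z=e+e'$ is a nonzero null vector, and for $x\in X$
we have
\begin{equation}\label{eq:parabolic}
\ip x{tx}=\ip{r_ex}{r_{e'}x}=-1-2\ip xz^2.
\end{equation}
Choose a splitting and let $\hat z$ be the positive multiple of $z$ with
$|\hat z_+|=|\hat z_-|=1$. Let $x(\tau)\in X$ be the point with
$x(\tau)_+=\tau\hat z_+$. Then
\[
\tau-\sqrt{1+\tau^2}\le\ip{x(\tau)}{\hat z}\le\tau+\sqrt{1+\tau^2}.
\]
The lower bound tends to zero as $\tau\to+\infty$, and the upper bound tends to
zero as $\tau\to-\infty$. By continuity, $\inf_\tau|\ip{x(\tau)}{\hat z}|=0$.
Now~\eqref{eq:parabolic} contradicts Lemma~\ref{lem:displacement}.
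\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition (ii) implies (i), and (iii) implies (ii) by
Proposition~\ref{prop:existence}. Assume (i), and suppose that $W_T$ is
irreducible affine of rank at least three. It is a Euclidean reflection group
whose root system is irreducible of rank at least two. Choose reflections
$r,r'\in W_T$ in distinct parallel mirrors, and a reflection $r''\in W_T$ whose
mirror is neither parallel nor perpendicular to them. The Euclidean
translations $t=rr'$ and $t''=r''tr''$ commute, and $t''\ne t^{\pm1}$.

By Lemma~\ref{lem:lorentz}, $t$ acts on a plane $\Pi$ of inertia $(1,1)$ with
eigenvalues $\mu^{\pm1}$, where $\mu>1$, and it fixes $\Pi^\perp$ pointwise.
Its two eigenlines in $\Pi$ are null. The element $t''$ preserves these lines
and multiplies them by reciprocal scalars. These scalars are eigenvalues of
$t''$, so they are $\mu^{\pm1}$ or both equal to one. In the first case
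$r''\Pi=\Pi$ and $t''=t^{\pm1}$, which is excluded. In the second case $\Pi$ is
orthogonal to $r''\Pi$. But if $r''=r_{e''}$ and $v\in\Pi$ is negative, then
\[
\ip v{r''v}=\ip vv-2\ip v{e''}^2<0.
\]
This contradiction proves (iii).

Finally, let $W=D_\infty^3$, whose nerve is the octahedron. By
Lemma~\ref{lem:lorentz}, each factor determines a plane of inertia $(1,1)$.
Distinct commuting reflections have orthogonal vectors, so the three planes are
mutually orthogonal. Hence $q+1\ge3$.
\end{proof}

\section{Linear representations and an example}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
Let the nerve $L$ be a subcomplex of a triangulation $T$ of $S^2$, and let $K$
be the barycentric subdivision of $T$ relative to $L$. Its simplices are the
sets $\sigma\cup\{\hat\tau_1,\dots,\hat\tau_k\}$, where $\sigma\in L$ may be
empty, the $\tau_i$ are simplices of $T$ not in $L$ with barycenters
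$\hat\tau_i$, and $\sigma\subsetneq\tau_1\subsetneq\dots\subsetneq\tau_k$.
Define a Coxeter group $W'$ on the vertices of $K$ by keeping the labels on
$L$, giving the new edges the label $2$, and giving nonadjacent pairs the label
$\infty$. Then $W$ is a standard subgroup of $W'$.

A set of pairwise adjacent vertices has the form
$A\cup\{\hat\tau_1,\dots,\hat\tau_k\}$, where $A\subseteq S$ and
$A\subseteq\tau_1\subsetneq\dots\subsetneq\tau_k$. It generates
$W_A\times(\ZZ/2)^k$, which is finite exactly when $A\in L$. Thus the nerve of
$W'$ is $K$. The generators of an irreducible affine standard subgroup of rank
at least three are pairwise adjacent, so such a subgroup of $W'$ would lie in
$W$. Theorem~\ref{thm:main} therefore embeds $W'$, and hence $W$, as a discrete
reflection subgroup of $\OO(3,3)$.

Let $W_0$ be the intersection of $W$ with the identity component of
$\OO(3,3)$. The action on $\Lambda^2\RR^4$ identifies this component with
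$\SL_4(\RR)/\{\pm I\}$. The preimage of $W_0$ in $\SL_4(\RR)$ is discrete and
finitely generated. By Mal'cev's theorem it is residually finite, so it has a
subgroup of finite index not containing $-I$. This subgroup maps isomorphically
onto a subgroup of finite index in $W$.
\end{proof}

\begin{remark}
Take two paths $a-c-d-b$ and $u-x-y-v$, and let
\[
K=\bigl(\{a,b\}*(u-x-y-v)\bigr)\cup\bigl(\{u,v\}*(a-c-d-b)\bigr),
\]
where $\{a,b\}$ and $\{u,v\}$ are pairs of nonadjacent vertices. The two joins
are disks with common boundary $a-u-b-v-a$, so $K$ is a $2$-sphere. All its
$3$-cycles are facial. Give the six edges of the paths arbitrary finite labels
and all other edges the label $2$. The resulting Coxeter group is irreducible,
has nerve $K$, and satisfies Theorem~\ref{thm:main}(iii).

Its orbifold is the union of two products of a $2$-orbifold with a mirrored
interval, glued along a Euclidean rectangle. Its orientable finite manifold
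covers are therefore graph manifolds, and their simplicial volume is
zero~\cite{Soma}. In contrast, Tamburelli~\cite{Tamburelli} proved that every
closed irreducible convex projective manifold of dimension at least two has
positive simplicial volume.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Andreev} E.~M. Andreev, \emph{Convex polyhedra in Lobachevski\u\i\
spaces}, Mat. Sb. \textbf{81(123)} (1970), 445--478.

\bibitem{Benoist} Y.~Benoist, \emph{Convexes divisibles IV: Structure du bord
en dimension $3$}, Invent. Math. \textbf{164} (2006), 249--278.

\bibitem{BK} J.~Beyrer and F.~Kassel, \emph{$\HH^{p,q}$-convex cocompactness
and higher higher Teichm\"uller spaces}, Geom. Funct. Anal. \textbf{35} (2025),
1223--1312.

\bibitem{Button} J.~O. Button, \emph{A $3$-manifold group which is not four
dimensional linear}, J. Pure Appl. Algebra \textbf{218} (2014), 1604--1619.

\bibitem{DGK} J.~Danciger, F.~Gu\'eritaud, and F.~Kassel, \emph{Convex
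cocompactness in pseudo-Riemannian hyperbolic spaces}, Geom. Dedicata
\textbf{192} (2018), 87--126.

\bibitem{Davis} M.~W. Davis, \emph{The geometry and topology of Coxeter
groups}, Princeton University Press, 2008.

\bibitem{Diaz} R.~D\'iaz, \emph{A generalization of Andreev's theorem},
J. Math. Soc. Japan \textbf{58} (2006), 333--349.

\bibitem{FPP} H.~de Fraysseix, J.~Pach, and R.~Pollack, \emph{How to draw a
planar graph on a grid}, Combinatorica \textbf{10} (1990), 41--51.

\bibitem{Kirby} R.~Kirby (ed.), \emph{Problems in low-dimensional topology},
Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997, 35--473.

\bibitem{LW} X.~Lai and X.~Wan, \emph{Positivity of simplicial volume and
uniqueness for the twelve-vertex flag three-spheres}, arXiv:2610.34743.

\bibitem{LM} G.-S. Lee and L.~Marquis, \emph{Anti-de Sitter strictly
GHC-regular groups which are not lattices}, Trans. Amer. Math. Soc.
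\textbf{372} (2019), 153--186.

\bibitem{MST} D.~Monclair, J.-M. Schlenker, and N.~Tholozan,
\emph{Gromov--Thurston manifolds and anti-de Sitter geometry},
arXiv:2310.12003.

\bibitem{RH} I.~Rivin and C.~D. Hodgson, \emph{A characterization of compact
convex polyhedra in hyperbolic $3$-space}, Invent. Math. \textbf{111} (1993),
77--111.

\bibitem{RHD} R.~K.~W. Roeder, J.~H. Hubbard, and W.~D. Dunbar,
\emph{Andreev's theorem on hyperbolic polyhedra}, Ann. Inst. Fourier
\textbf{57} (2007), 825--882.

\bibitem{Soma} T.~Soma, \emph{The Gromov invariant of links}, Invent. Math.
\textbf{64} (1981), 445--454.

\bibitem{Tamburelli} A.~Tamburelli, \emph{Positivity of simplicial volume of
convex projective manifolds}, arXiv:2611.20237.

\bibitem{Vinberg} \`E.~B. Vinberg, \emph{Discrete linear groups generated by
reflections}, Math. USSR-Izv. \textbf{5} (1971), 1083--1119.

\end{thebibliography}
\end{document}
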